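# The discrete Painlevé transcendents: finite order, irreducibility and algebraic independence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every birational difference system with polynomial degree growth has meromorphic solutions of finite order through arbitrary initial data. In particular, all discrete Painlevé equations have the finite-order Painlevé property of Ablowitz, Halburd and Herbst. We then treat every equation in Sakai's classification, including the elliptic one, for all values of the parameters. A solution that is neither algebraic nor of Riccati type satisfies no algebraic differential equation, and any number of such solutions are differentially independent unless two are related by an isogeny.

## 1. Introduction

The Painlevé differential equations have two basic properties: their solutions are meromorphic, and those solutions are new functions. Sakai [Sa] classified their discrete analogues, with the elliptic Painlevé equation at the top. Rains [R1] gave an isomonodromy interpretation of its hypergeometric solutions as a step towards the general solution, and that interpretation has been completed in [Y, R2]. Here we prove the two basic properties throughout Sakai's classification.

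### Previous results

*Finite order.* Ablowitz, Halburd and Herbst [AHH] proposed the existence of sufficiently many meromorphic solutions of finite order as the Painlevé property for difference equations. Halburd and Korhonen [HK] proved that, within a large class, this condition singles out the discrete Painlevé equations and linearizable ones. They left open whether the non-autonomous equations have such solutions.

Shimomura [Sh] constructed meromorphic solutions of some of these equations. To my knowledge, finite order was known only for autonomous equations, linear equations (see [CR]), and special solutions.

*Transcendence.* Nishioka proved irreducibility for equations of types $D_7^{(1)}$, $A_7^{(1)}$ and $A_6^{(1)}$ by computations specific to each (see [Ni] and the references in [CD]). Casale and Davy [CD] found the Galois groupoid for very general parameters, by degeneration to differential equations. Arreche, Dreyfus and Roques [ADR] proved differential transcendence for generic elliptic hypergeometric functions, which solve linear equations. For generic Painlevé *differential* equations, algebraic independence theorems are due to Nagloo and Pillay [NP].

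### Existence

Let $\mathcal M$ be the field of meromorphic functions of finite order on $\mathbb C$. For a birational self-map $\phi$ of affine $d$-space over $\mathcal M$, put
$$\phi_n(t,\cdot)=\phi(t+n-1,\cdot)\circ\cdots\circ\phi(t,\cdot).$$
Let $d_n$ be the degree of $\phi_n$ as a map of $\mathbb P^d$. We write $T(r,\cdot)$ for the Nevanlinna characteristic.

**Theorem A.** *Suppose $d_n$ grows at most polynomially. For every $p\in\mathcal M^d$, $t_0\in\mathbb C$ and $m\in\mathbb N$, the system*
$$x(t+1)=\phi(t,x(t))$$
*has a solution $x\in\mathcal M^d$ with $x-p=O((t-t_0)^m)$. It can be chosen so that $T(r,x_i)\ge r^m$ for all $i$ and all large $r$, and so that it does not lie in a given hypersurface defined over $\mathcal M$.*

The lower bound shows that the solutions can be taken admissible in the sense of [HK]. The theorem applies, for example, to
$$w(t+1)+w(t)+w(t-1)=\frac{at+b}{w(t)}+c,\qquad w(t+1)+w(t-1)=\frac{(at+b)w(t)+c}{1-w(t)^2},$$
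where $a,b,c$ are constants or $1$-periodic functions of finite order.

### Transcendence

Let $\sigma$ be the shift $t\mapsto t+1$ and let $\partial=d/dt$. Let $\mathbb K$ be one of the following fields:

- $\mathbb C(t)$;
- $\mathbb C(e^{ht})$, with $e^h$ not a root of unity;
- the field of elliptic functions for a lattice containing no nonzero integer.

A *Sakai surface* is a smooth projective rational surface $X$ with $-K_X$ nef and $h^0(-mK_X)=1$ for all $m\ge1$. Let $D$ be its anticanonical divisor, and let $\omega$ be a rational 2-form with divisor $-D$.

A *discrete Painlevé equation* is a Sakai surface $X$, obtained from $\mathbb P^2$ by nine successive blow-ups of $\mathbb K$-points, with an isomorphism $\phi:X\to X^\sigma$ such that:

- the induced isometry $T$ of $\operatorname{Pic}X$ has infinite order;
- an iterate of $\phi$ preserves a suitably normalized $\omega$.

A *solution* is a point $x$ with $\sigma x=\phi(x)$. Its *coordinates* are its two affine coordinates in $\mathbb P^2$.

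This is the setting constructed in [Sa]. It covers the additive, multiplicative and elliptic equations, in every translation direction and for all parameters. The condition on $h^0$ says that the step is not torsion, which excludes only the autonomous and periodic cases. Here $d_n=O(n^2)$ [Ta], so Theorem A applies.

An irreducible curve $\Gamma$ is *null* if $\Gamma\cdot D=0$. The null curves are the components of $D$ and finitely many $(-2)$-curves (Lemma 3.1). A solution is *special* if it lies on a null curve. The curve $D$ is the boundary of the phase space. On a $(-2)$-curve an iterate of $\phi$ is a difference Riccati equation, and this is the source of the hypergeometric solutions of [KMNOY, R1].

Let $U$ be the complement of the null curves. Proposition 3.3 shows that its universal étale cover is finite and compactifies to another Sakai surface $\tilde X$. Solutions $x_1,x_2$ of two equations are *isogenous* if some isomorphism $\tilde X_1\to\tilde X_2$ over $\overline{\mathbb K}$ conjugates iterates of the equations and takes a lift of $x_1$ to a lift of $x_2$.

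Let $F$ be the field of all meromorphic functions on $\mathbb C$, or any extension of $\mathbb K$ to which the automorphism $\sigma$ and the derivation $\partial$ extend and commute. An intermediate field is *stable* if it is preserved by $\sigma^{\pm1}$ and $\partial$. Functions are *differentially independent* if they and all their derivatives are algebraically independent.

**Theorem B.** *Let $L$ be stable. Let $x_1,\dots,x_r$ be non-special solutions in $F$ of discrete Painlevé equations over $\mathbb K$, none of them algebraic over $L$.*

1. *The two coordinates of each $x_i$ are differentially independent over $L$.*
2. *All $2r$ coordinates are differentially independent over $L$, unless two of the $x_i$ are isogenous.*

Functions algebraic over $\mathbb K$ have order at most $2$. So Theorem A supplies finite-order solutions satisfying (1), with $L=\mathbb K$, through all initial data.

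For the elliptic equation without $(-2)$-curves, $U$ is simply connected, since a meridian of $D$ bounds a disc in a $(-1)$-curve. If also $\operatorname{Aut}X_{\overline{\mathbb K}}=1$, then *any* distinct non-algebraic solutions off $D$ are differentially independent.

**Corollary C (irreducibility).** *Let $\mathbb K=L_0\subset\dots\subset L_s$ be stable fields. Suppose each step either has differential transcendence degree at most $1$, or is differentially generated by a solution of an invertible linear difference system. Then every non-special solution that is not algebraic over $\mathbb K$ has differentially independent coordinates over $L_s$.*

Such towers can contain periodic functions, elliptic gamma functions, elliptic hypergeometric functions, and all meromorphic solutions of algebraic differential equations.

**Corollary D.** *For all parameters, an $\omega$-preserving iterate of a discrete Painlevé equation has no nonconstant rational invariant on symplectic frames of any order. Thus its Galois groupoid, in the sense of [CD], is the full area-preserving groupoid.*

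I do not determine the minimal order in Theorem A, nor do I classify the algebraic solutions. The plan of excluding invariant webs and affine structures in §4 follows Casale [Ca] and Cantat–Loray [CL].

## 2. Proof of Theorem A

We first solve the equation on a strip of width one. Allowing poles inside the strip decouples its two edges. We then bound the growth by averaging over a family of such solutions.

### 2.1. Preparation

After translating $x$ by a constant vector, write $\phi=P/Q$, where $P$ and $Q$ have entire coefficients of finite order and $Q(t,0)\not\equiv0$. We may also assume
$$\phi(t,x)=b(t)+A(t)x+R(t,x),\qquad \det A\not\equiv0,\qquad R=O(|x|^2).$$

Fix $s$ larger than $m$ and larger than the orders of the $p_i$. Choose nonzero entire functions $g,\kappa_0$ of finite order such that:

- $gA^{-1}$, $g(t)b(t-1)$ and $gp$ are entire;
- $\kappa_0$ vanishes to order $m$ at $t_0$, and vanishes at $t_0+ij^{1/s}$ for all integers $j\ge1$.

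Put $\kappa=g\kappa_0$.

By the minimum modulus theorem [Ti, §8.71], a nonzero $f\in\mathcal M$ satisfies $\bigl|\log|f(t)|\bigr|\le C(1+|t|)^\nu$ for large $\nu$, outside discs of radius $(1+|a|)^{-\nu}$ about its zeros and poles $a$. These radii are summable. Hence almost every vertical line contains no zero or pole and meets only finitely many of the doubled discs.

Apply this to $g$, $\kappa$, $Q(t,0)$, $\det A$, the nonzero entries of $A^{\pm1}$, $b$ and $p$, and the shifts of all these by $\pm1$. Take $\nu$ divisible by $4$. Translate $t$ so that the imaginary axis is such a line and $0<\operatorname{Re}t_0<1$. Put
$$\Sigma=\{|\operatorname{Re}t|<\epsilon(1+|\operatorname{Im}t|)^{-\nu}\},\qquad E(t)=\exp(1+|t|^\nu),$$
$$S=\Sigma\cup\{0<\operatorname{Re}t<1\}\cup(\Sigma+1).$$
For small $\epsilon$, the following hold on $\Sigma$:

- all the listed functions have modulus between $E^{-C}$ and $E^C$;
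- $|R(t,x)|\le E^C|x|^2$ whenever $|x|\le E^{-C}$;
- $\operatorname{Re}(1+t^\nu)\ge\frac12\log E$.

For real $u,v$ with $|u|\le1$,
$$\operatorname{Re}(u+iv)^{\nu+1}=u\bigl((\nu+1)v^\nu+O(1+v^{\nu-2})\bigr).$$
So, for large $C_1,C_2$, the polynomial $H=C_1\bigl((t-\frac12)^{\nu+1}+C_2(t-\frac12)\bigr)$ satisfies
$$\operatorname{Re}H(t)\le-\log E(t),\qquad \operatorname{Re}H(t+1)\ge\log E(t)\qquad(t\in\Sigma).$$
For large $\lambda$, define a meromorphic partition of unity by
$$Z=1+\kappa(e^{-\lambda H}+e^{\lambda H}),\qquad (\theta_0,\theta_1,\theta_2)=Z^{-1}(\kappa e^{-\lambda H},\ \kappa e^{\lambda H},\ 1).$$
For $t\in\Sigma$, this triple is within $E(t)^{C-\lambda}$ of $(1,0,0)$ at $t$, and of $(0,1,0)$ at $t+1$. The constant $C$ does not depend on $\lambda$.

### 2.2. A family of solutions

Let $\mathcal B$ be the Banach space of holomorphic maps $y:\Sigma\to\mathbb C^d$ with $\|y\|=\sup E|y|<\infty$. Let $\gamma_\pm$ be the upward curves $\operatorname{Re}\tau=\pm\frac\epsilon2(1+|\operatorname{Im}\tau|)^{-\nu}$, and set
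$$y_\pm(t)=\frac1{2\pi i}\int_{\gamma_\mp}\frac{y(\tau)}{t-\tau}\,d\tau .$$
Then $|y_\pm|\le C\|y\|$ on $\pm\operatorname{Re}t\ge0$, and $y=y_+-y_-$ between the curves. This identity extends both functions to all of $\Sigma$, with bounds of the same form.

Put $W=\exp(-N(1+t^\nu))$, so that $E^{-N}\le|W|\le E^{-N/2}$ on $\Sigma$. For $c\in\mathbb C^d$ with $|c|<3$, and $\|y\|<1$, define
$$\alpha=WA^{-1}(c+y_+),\qquad \beta=b+W(c+y_-),$$
$$x(t)=\theta_0(t)\alpha(t)+\theta_1(t)\beta(t-1)+\theta_2(t)p(t).$$
The function $x$ is meromorphic on $S$. For $t\in\Sigma$, the errors
$$e_0=x(t)-\alpha(t),\qquad e_1=x(t+1)-\beta(t)$$
are bounded by $E^{C_N-\lambda}$, where $C_N$ does not depend on $\lambda$. Substitution shows that the difference equation on $\Sigma$ is equivalent to
$$y=\Psi(y,c):=W^{-1}\bigl(e_1-Ae_0-R(t,x(t))\bigr).$$

If $N$ is large and $\lambda$ is large in terms of $N$, then $|x|\le E^C|W|$ on $\Sigma$, with $C$ independent of $N$ and $\lambda$. Hence
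$$|\Psi|\le E^{C-N/2}+E^{C_N-\lambda}.$$
Given a small $\eta>0$, choose $N$ and then $\lambda$ so that $\|\Psi\|\le\eta$ and $|W^{-1}Ae_0|\le\eta$.

The map $\Psi$ is holomorphic, so Cauchy's estimate makes it a contraction of the ball $\|y\|\le\frac12$. Its fixed point depends holomorphically on $c$ and gives a solution $x(t,c)$ on $S$. From now on constants may depend on $N$ and $\lambda$.

On $\Sigma$ we have $x=WA^{-1}(c+O(\eta))$. Cauchy's estimate in $c$ therefore gives
$$|\det\partial_cx(t,0)|\ge E^{-C}\qquad(t\in\Sigma).\tag{1}$$
Consequently, for almost every $c$, the solution lies in none of any given countable family of hypersurfaces over $\mathcal M$. Put $\phi_{-n}(t,\cdot)=\phi_n(t-n,\cdot)^{-1}$. For almost every $c$, the formulas
$$x(t+n,c)=\phi_n(t,x(t,c))\qquad(t\in S,\ n\in\mathbb Z)$$
then make sense and agree on overlaps. They define a meromorphic solution on $\mathbb C$.

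On $S$ we have
$$x-p=\kappa_0Z^{-1}\bigl[e^{-\lambda H}g\,(\alpha-p)+e^{\lambda H}g\,(\beta(t-1)-p)\bigr].$$
The bracket is holomorphic, and $Z=1$ at the zeros of $\kappa_0$. So $x$ has the required jet at $t_0$, and $x_i-p_i$ has at least a constant times $r^s$ zeros in $|t|<r$. For almost every $c$ we have $x_i\not\equiv p_i$, and the first main theorem gives $T(r,x_i)\ge r^m$ for large $r$.

### 2.3. Growth

Let $\mathbb B_r\subset\mathbb C^{d+1}$ be the ball of radius $r$. Let $\mathbf m(f)$ be the mean of $\log|f|$ over $\mathbb B_1$.

**Lemma 2.1.** *Let $M\ge2$. Let $f:\mathbb B_2\to\mathbb C^{d+1}$ be holomorphic, with $|f|\le M$ and $|\det f'(a)|\ge1/M$ for some $a\in\mathbb B_{1/2}$. Then every nonzero homogeneous polynomial map $G$ of degree $e$ satisfies*
$$|\mathbf m(G\circ f)-\mathbf m(G)|\le C_d\,e\log M .$$

*Proof.* Normalize $\sup_{\mathbb B_1}|G|=1$, so that $\log|G\circ f|\le e\log M$. By Cauchy's estimates and the inverse function theorem, $f(\mathbb B_1)$ contains a ball of radius $M^{-C}$ about $f(a)$. The concentric ball of radius $M+1$ contains $\mathbb B_1$. Bernstein's inequality therefore gives $\sup_{\mathbb B_1}\log|G\circ f|\ge-Ce\log M$.

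A subharmonic function $u\le0$ on $\mathbb B_2$ satisfies $\int_{\mathbb B_1}|u|\le C\inf_{\mathbb B_1}|u|$. Thus $|\mathbf m(G\circ f)|\le Ce\log M$. Apply this also to $f=\mathrm{id}$. ∎

*The iterates.* Let $F_n(t,z)$ be a homogeneous lift of $\phi_n$ of degree $d_n$, whose coefficients are entire and have no common zero. Let $\hat\phi$ be a homogeneous lift of $\phi$ with entire coefficients of finite order. By Gauss's lemma,
$$F_n(t+1,\hat\phi(t,z))=G_n(t,z)F_{n+1}(t,z),$$
where the scalar polynomial $G_n$ has entire coefficients. The functions $v_n(t)=\mathbf m(F_n(t,\cdot))$ and $\mathbf m(G_n(t,\cdot))$ are subharmonic.

Choose $a\in\mathbb B_{1/2}$ with $\det\partial_z\hat\phi(t,a)\not\equiv0$. Lemma 2.1 gives, almost everywhere,
$$\bigl|v_{n+1}(t)+\mathbf m(G_n(t,\cdot))-v_n(t+1)\bigr|\le d_n\,\ell(t).$$
By Jensen's formula, the integral of $\ell$ over $|t|<r$ grows polynomially.

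Integrate against $\Delta\rho_w$, where $\rho_w(t)=\rho(t-w)$ for a fixed bump function $\rho\ge0$. The $G_n$ term has the favourable sign, so
$$\int\rho_w\,\Delta v_{n+1}\le\int\rho_{w+1}\,\Delta v_n+Cd_n(1+|w|)^C.$$
Iterating and using the bound on $d_n$, we obtain
$$\Delta v_n\bigl(\{|t-w|<3\}\bigr)\le C(1+n+|w|)^C.\tag{2}$$

*The solutions.* For $z=(z_0,c)$, put
$$f(t,z)=e^{z_0}g(t)Z(t)\,(1,x(t,c)).$$
This map is holomorphic on $S\times\mathbb B_2$, and $\log|f|\le C(1+|t|)^C$ there. Its Jacobian in $z$ at $z=0$ is
$$J(t)=(gZ)^{d+1}\det\partial_cx(t,0).$$
So $\log|J|$ has a polynomial upper bound on $S$. By (1), it has a polynomial lower bound on $\Sigma$.

Let $S_j=[0,1]+i[j,j+1]$. Choose $\delta\asymp(1+|j|)^{-\nu}$ so that the $3\delta$-neighbourhood of $S_j$ lies in $S$. Each point of the $\delta$-neighbourhood $S_j'$ is joined to $ij$ by a Harnack chain of $O(\log(2/\delta))$ discs in the larger neighbourhood. Along such a chain, the mean modulus of a nonpositive subharmonic function grows by at most a bounded factor per disc. Applied to $\log|J|$ minus its upper bound, this gives
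$$\int_{S'_j}\bigl|\log|J|\bigr|\le C(1+|j|)^C.$$

Put $u_n(t)=\mathbf m\bigl(F_n(t,f(t,\cdot))\bigr)$. Lemma 2.1 now gives
$$\int_{S_j'}|u_n-v_n|\le Cd_n(1+|j|)^C.$$
Test against a cutoff function with Laplacian $O(\delta^{-2})$ and use (2). This yields
$$\Delta u_n(S_j)\le C(1+n+|j|)^C.\tag{3}$$

Let $a_{n,j}(c)$ be the Fubini–Study area of $x(\cdot,c)$ over $S_j+n$. By Poincaré–Lelong and Fubini, the mean of $a_{n,j}$ over $\mathbb B_1$ is at most a constant times $\Delta u_n(S_j)$. The same argument applies to negative $n$, because $\deg\phi_{-n}\le d_n^{\,d-1}$. So (3) implies that, for some $C'$,
$$\sum_{n,j\in\mathbb Z}(1+|n|+|j|)^{-C'}a_{n,j}(c)<\infty$$
for almost every $c$ with $|c|<1$.

For such $c$, the area over $|t|<r$ grows polynomially. By the Ahlfors–Shimizu formula, $x(\cdot,c)$ has finite order. This proves Theorem A. ∎

## 3. The geometry of the phase space

In this section $k$ is an algebraically closed field of characteristic zero with an automorphism $\sigma$. We take a Sakai surface $X$ over $k$ and an isomorphism $\phi:X\to X^\sigma$ with $T$ of infinite order.

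We view $\Phi=\sigma^{-1}\circ\phi$ as a semilinear automorphism of $X$, whose fixed points are the solutions. An object is *periodic* if some power of $\Phi$ fixes it. We pass to iterates freely. For topological arguments we embed a countable field of definition in $\mathbb C$.

**Lemma 3.1.**

1. *There are finitely many null curves. Those outside $D$ are $(-2)$-curves disjoint from $D$, and their intersection matrix is negative definite.*
2. *A periodic divisor class is orthogonal to $D$. Hence the periodic irreducible curves are exactly the null curves, and there is no periodic pencil.*
3. *Every regular function on a connected finite étale cover of $U$ is constant.*

*Proof.* (1) Riemann–Roch gives $D^2=0$, so the components of $D$ are null. By the Hodge index theorem, $D^\perp$ is negative semidefinite with radical $\mathbb QD$. Since $h^0(mD)=1$, an effective divisor numerically proportional to $D$ is a multiple of $D$.

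It follows that every nonzero effective combination of null curves outside $D$ has negative square. Separating positive and negative parts gives the same for every nonzero combination. These curves are therefore linearly independent. Adjunction shows that they are $(-2)$-curves.

(2) If $T^n$ fixes a class $\Gamma$ with $\Gamma\cdot D\ne0$, it fixes a class $\Gamma+mD$ of positive square. The orthogonal complement of that class is definite, so $T$ would have finite order. Conversely, $\Phi$ permutes the finitely many null curves.

(3) The level curves of a nonconstant regular function on $U$ are linearly equivalent to its polar divisor. They would all consist of null curves, contradicting (1). On a cover, apply this to the coefficients of the characteristic polynomial. ∎

Over $\mathbb C$, Lefschetz duality shows that the image of $\iota:H_2(U,\mathbb Q)\to H_2(X,\mathbb Q)$ is the orthogonal complement $\mathcal Q$ of the null curves. In particular, it contains $[D]$. The next lemma expresses a standard property of Sakai's period map.

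**Lemma 3.2.** *If $\iota\gamma=[D]$, then $\int_\gamma\omega\ne0$. In particular, $\omega$ is not exact on any finite cover of $U$.*

*Proof.* Let $j:X\setminus D\to X$ be the inclusion and let $\mathcal G=\ker(\mathcal O_X^*\to\mathcal O_D^*)$. The exponential sequence
$$0\to j_!\mathbb Z\to\mathcal O(-D)\to\mathcal G\to1$$
gives an exact sequence
$$H^1(X,\mathcal G)\to H^2_c(X\setminus D,\mathbb Z)\to H^2(X,\mathcal O(-D))\cong\mathbb C.$$
By Serre duality, the last map is integration against $\omega$.

Suppose the period vanishes, and choose $m>0$ with $m\gamma$ integral. Then $m\gamma$ comes from $H^1(X,\mathcal G)$. Since $\operatorname{Pic}X=H^2(X,\mathbb Z)$, the bundle $\mathcal O(mD)$ is trivial on the scheme $D$.

Riemann–Roch gives $h^1((m-1)D)=0$. Restricting to $D$ then gives $h^0(mD)=1+h^0(\mathcal O_D)\ge2$, a contradiction. ∎

**Proposition 3.3.** *The étale fundamental group of $U$ is finite. The universal cover is an open subset of the open part $\tilde U$ of a Sakai surface $\tilde X$. A power of any lift of $\Phi$ acts on $\tilde X$, with infinite order on $\operatorname{Pic}\tilde X$. Moreover, $H^0(\tilde U,\Omega^1)=0$.*

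*Proof.* Let $V\to U$ be a connected finite étale cover. Let $f:Y\to X$ be the minimal resolution of the normalization of $X$ in $k(V)$. There are finitely many covers of each degree, so a power of $\Phi$ lifts to $Y$.

*Step 1: $Y$ is rational.* By Lemma 3.1(1), we can add to an ample class a nonnegative combination of the null curves outside $D$ to obtain a nef class $H$. This class is orthogonal to those curves and positive on all others.

Over a component of $D$ of multiplicity $m$, with ramification index $e$, the form $f^*\omega$ has order $-em+e-1<0$. All other components of its divisor are orthogonal to $f^*H$. Hence $K_Y\cdot f^*H<0$, and $Y$ is birationally ruled.

If $Y$ were irrational, the fibre class of its Albanese map would be periodic. The images of all the fibres would then be null curves, which is impossible.

*Step 2: finiteness.* Since $Y$ is simply connected, $H^1(V,\mathbb Q)$ is the space of linear relations among the classes of the curves in $Y\setminus V$. A relation would give a nonconstant unit on $V$. So $b_1(V)=0$ for every $V$. In other words, every open subgroup of $\pi=\pi_1^{\text{ét}}(U)$ has finite abelianization.

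By Step 1, every finite quotient of $\pi$ embeds in the plane Cremona group. By Serre's theorem [Se, Theorem 5.3], there is a constant $J$ such that every finite subgroup of that group has an abelian subgroup of index at most $J$.

Let $\pi_0$ be the intersection of the open subgroups of $\pi$ of index at most $J$. It is open, because $\pi$ is topologically finitely generated. Its image in each finite quotient of $\pi$ is abelian. Thus $\pi_0$ is abelian, hence finite, and $\pi$ is finite.

*Step 3: the model.* Let $V$ be the universal cover, and put $P=f^*D$. Then $P$ is nef and $P^2=K_Y\cdot P=0$. The curves orthogonal to $P$ are exactly those of $Y\setminus V$. By Lemma 3.1(3), an effective divisor numerically proportional to $P$ is a multiple of $P$.

Contract $(-1)$-curves orthogonal to $P$ until none remain, and call the result $\tilde X$. The divisor $P$ descends with the same numerical properties. A power of the lift fixes the contracted curves, so it descends too, and it still has infinite order on the Picard group.

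On $\tilde X$, every curve $\Gamma$ orthogonal to $P$ has $K\cdot\Gamma\ge0$. This follows from adjunction if $\Gamma^2<0$, and from proportionality to $P$ if $\Gamma^2=0$.

Write $\operatorname{div}\omega=B_+-B_-$ on $\tilde X$, with $B_\pm$ effective and without common components. Then $B_-\ne0$, and its support lies in that of $P$. We have
$$0\le K\cdot B_+\le B_+^2\le0.$$
So $B_+$ is a multiple of $P$, and therefore $B_+=0$.

Since $K\cdot P=0$, the class $K$ is orthogonal to every component of $P$. Hence $B_-^2=0$, and $B_-$ is a positive multiple of $P$. Thus $\tilde X$ is a Sakai surface. Its open part contains $V$, so it has trivial étale fundamental group.

*Step 4: forms.* A regular 1-form $\eta$ on $\tilde U$ satisfies $d\eta=c\,\omega$ with $c$ constant. Lemma 3.2 gives $c=0$. Since $b_1(\tilde U)=0$, the algebraic de Rham theorem shows that $\eta$ is the differential of a regular function. So $\eta=0$. ∎

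**Lemma 3.4.**

1. *Extend $\Phi^*$ to an algebraic closure of $k(X)$. Then $k(\tilde X)$ is the largest finite extension of $k(X)$ preserved by a power of $\Phi^*$.*
2. *A birational map $g:X_1\dashrightarrow X_2$ between two such surfaces that conjugates iterates of $\Phi_1$ and $\Phi_2$ is an isomorphism.*

*Proof.* (1) The branch curves of a preserved extension are periodic. By purity, the extension is unramified over $U$. Conversely, the maximal extension unramified over $U$ is preserved.

(2) Suppose $g$ is not a morphism, and resolve it with the fewest possible blow-ups. The last exceptional curve $e$ is not contracted by the resulting morphism $q$ to $X_2$. The relative canonical divisor of $q$ is effective and does not contain $e$, so $K_{X_2}\cdot q(e)\le-1$.

But $q(e)$ is one of the finitely many curves contracted by $g^{-1}$. It is therefore periodic, hence null, a contradiction. The same argument applies to $g^{-1}$. ∎

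## 4. There are no further differential invariants

Now let $(X,\phi)$ be a discrete Painlevé equation, replaced by an iterate that preserves $\omega$. Let $k$ be *any* algebraically closed extension of $\mathbb K$ with an automorphism extending $\sigma$. No derivation on $k$ is needed.

Put $M=\overline{k(X)}$, and extend $\sigma=\Phi^*$ to $M$. Let $\Theta$ be the tangent bundle of $U$. Viewing $X$ as a family of surfaces $X_t$, let $J_n\to U$ be the bundle of $n$-jets of sections $t\mapsto x(t)$. It is defined over $\mathbb K$, and $J_1$ is an affine bundle under $\Theta$.

**Proposition 4.1.** *Over the generic point $\operatorname{Spec}M\to X_k$ there is:*

* (a) *no periodic line in $\Theta$;*
* (b) *no periodic torsion-free connection preserving $\omega$;*
* (c) *no periodic point of $J_1$.*

*Proof.* (a) By Lemma 3.4(1), such a line defines a periodic foliation $\mathcal F$ on $\tilde X$. Miyaoka's theorem [Br, Chapter 7] states that if $K_{\mathcal F}$ is not pseudoeffective, then $\mathcal F$ is a foliation by rational curves. That would give a periodic pencil. So $K_{\mathcal F}$ is pseudoeffective.

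Being periodic, $K_{\mathcal F}$ is orthogonal to the anticanonical divisor $\tilde D$. Both parts of its Zariski decomposition are then orthogonal to $\tilde D$. Hence the nef part is proportional to $\tilde D$, and the negative part is supported on null curves.

Thus $K_{\mathcal F}$ is torsion on $\tilde U$. It is trivial there, because $\tilde U$ has no nontrivial étale covers. We obtain a nonzero regular vector field on $\tilde U$. Contracting it with $\omega$ contradicts Proposition 3.3.

By (a), $\operatorname{Sym}^e\Theta^*\otimes M$ has no nonzero periodic element for $e\ge1$, since the linear factors of such an element would be periodic. The objects in (b) and (c) form affine spaces under $\operatorname{Sym}^3\Theta^*$ and $\Theta\cong\Theta^*$ respectively. So a periodic one is unique.

Its finitely many conjugates over $k(X)$ are also periodic, so it is defined over $k(X)$. Its polar curves are periodic, so it is regular on $U$. It remains to exclude such regular objects.

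(b) The curvature is a periodic section of $\operatorname{Sym}^2\Theta^*$, so it vanishes. The connection therefore defines an affine structure on $U$ with holonomy in $\mathrm{SL}_2(\mathbb C)\ltimes\mathbb C^2$.

A finitely generated linear group is residually finite, by Malcev's theorem. So the holonomy is finite, by Proposition 3.3. On a finite cover the affine coordinates $u,v$ are single-valued and $\omega=du\wedge dv$. This contradicts Lemma 3.2.

(c) The class of $J_1$ in $H^1(U,\Theta)$ vanishes over $k$, hence over $\mathbb K$. So $\partial$ lifts to a regular vector field $\xi$ on the family $(U_t)$, over a Zariski open part of the base curve. Shrink the base so that the family of pairs $(X_t,U_t)$ is topologically locally trivial.

By Lemma 3.1(3), $L_\xi\omega=c(t)\omega$ on the fibres. Hence parallel transport changes the period map
$$\chi:H_2(U_t,\mathbb Q)\to\mathbb C,\qquad\chi(\gamma)=\int_\gamma\omega,$$
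only by a scalar factor.

Pass to an iterate for which $T$ fixes every null curve and acts trivially on the definite space $D^\perp/\mathbb QD$. Then $T\beta=\beta+\ell(\beta)D$ on $D^\perp$, for a linear form $\ell$. An isometry fixing $D^\perp$ pointwise is the identity, so $\ell\ne0$. The space $D^\perp$ is spanned by $\mathcal Q$ and the null curves, so $\ell(\beta)\ne0$ for some $\beta\in\mathcal Q$.

Fix a very general $t$. Follow $\phi$ by parallel transport back to $t$. The local system $\operatorname{Pic}X_t$ is constant, so we obtain an automorphism $\tau$ of $H_2(U_t,\mathbb Q)$ and a scalar $\mu$ with
$$\iota\tau=T^{\pm1}\iota,\qquad\chi\tau=\mu\chi.$$

Suppose $\mu=1$. Choose $\tilde\beta$ with $\iota\tilde\beta=\beta$. Then $\tau\tilde\beta-\tilde\beta$ has period zero and maps to a nonzero multiple of $[D]$, contradicting Lemma 3.2.

Suppose $\mu\ne1$. Then multiplication by $\mu-1$ is a bijection of the finite-dimensional $\mathbb Q$-space $\Pi=\chi(\ker\iota)$. If $\iota\gamma=[D]$, then $(\mu-1)\chi(\gamma)\in\Pi$, so $\chi(\gamma)\in\Pi$. Changing $\gamma$ by an element of $\ker\iota$ makes its period zero, which again contradicts Lemma 3.2. ∎

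An *$n$-frame* at $x\in U_t$ is the $n$-jet at the origin of a map
$$(s,u_1,u_2)\mapsto\psi(s,u)\in U_{t+s},\qquad\psi(0,0)=x,\qquad\psi(s,\cdot)^*\omega=du_1\wedge du_2.$$
The $n$-frames form a principal bundle $P_n\to U$ over $\mathbb K$, on which $\Phi$ acts. Its group $G_n$ consists of the $n$-jets of origin-preserving maps $(s,u)\mapsto(s,g(s,u))$ that preserve area in $u$.

**Proposition 4.2.** *No proper periodic closed subset of $(P_n)_k$ dominates $X_k$.*

*Proof.* We may assume $n\ge2$. In the fibre of $P_n$ over $\operatorname{Spec}M$, choose a nonempty irreducible periodic closed set $Z$ of minimal dimension. We must show that $Z$ is the whole fibre.

*Step 1: $Z$ is an orbit of a subgroup.* The $\sigma$-periodic elements of $M$ form an algebraically closed field $C$. For $g\in G_n(C)$, the set $Z\cap Zg$ is periodic, so it is empty or equal to $Z$.

The set $Z^{-1}Z=\{g:Z\cap Zg\ne\emptyset\}$ is irreducible, constructible, and preserved by a power of $\sigma$. Its closure is therefore defined over $C$, and its $C$-points are dense in it. These points stabilize $Z$. Hence $Z^{-1}Z$ is the stabilizer $H$ of $Z$. It is a connected subgroup defined over $C$, and $Z=zH$ for any $z\in Z$.

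If $H$ fixes a $C$-point of a $G_n$-variety, then $z$ carries that point to a periodic point of the associated bundle. By Proposition 4.1, $H$ fixes none of the following at the origin: a tangent line in the $u$-plane, a value of a symplectic torsion-free connection, or a 1-jet of a section.

*Step 2: $H=G_n$.* Let $S^e$ be the irreducible $\mathrm{SL}_2$-module of forms of degree $e$ in $u$. Identify vector fields with their Hamiltonians. Then
$$\operatorname{Lie}G_n=\bigoplus_{j\ge0,\ e\ge1,\ 1\le j+e-1\le n}s^jS^e=S^2\ltimes\mathfrak n,$$
where $S^2=\mathfrak{sl}_2$ and $\mathfrak n$ is nilpotent. Modulo truncation,
$$[S^3,S^e]=S^{e+1},\qquad[sS^1,S^3]=sS^2,\qquad[sS^2,s^jS^e]=s^{j+1}S^e,$$
because each left side is a nonzero submodule of the right side. So $[\mathfrak n,\mathfrak n]$ is the sum of all the summands of $\mathfrak n$ other than $sS^1$ and $S^3$.

Since $H$ is connected and fixes no line, it surjects onto $\mathrm{SL}_2$. By conjugacy of Levi subgroups, we may assume $H\supset\mathrm{SL}_2$. The image of $\operatorname{Lie}H\cap\mathfrak n$ in
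$$\mathfrak n/[\mathfrak n,\mathfrak n]=sS^1\oplus S^3$$
is then a submodule.

If this image lies in $S^3$, then $H$ fixes the 1-jet of the section $u=0$. If it lies in $sS^1$, then $H$ fixes the value of the standard flat connection. Both cases are excluded, so the image is everything. Since $\mathfrak n$ is nilpotent, $H=G_n$. ∎

*Proof of Corollary D.* Suppose an invariant rational function on $P_n$ does not lie in $\mathbb K$. Its general level sets are periodic hypersurfaces. By Proposition 4.2, their components lie over periodic curves in $U$, and there are none. So the function is an invariant element of $\mathbb K$, hence constant. The bundle of fibrewise symplectic frames is a quotient of $P_n$, so the same holds there. ∎

## 5. Proofs of Theorem B and Corollary C

Extend $\sigma$ and $\partial$ to $\overline F$, and put $k=\overline L$. The locus over $k$ of a solution is periodic. Lemma 3.1(2) therefore gives the following fact, which uses no derivation.

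$(*)$ *Over any extension of $\mathbb K$ preserved by $\sigma^{\pm1}$, a non-special solution has transcendence degree $0$ or $2$.*

### Theorem B(1)

By $(*)$, $x_i$ is a generic point of its surface over $k$. Its $n$-jet is fixed by $\Phi$, because $\sigma$ and $\partial$ commute. So the locus of this jet in $J_n$ is periodic and dominates the surface.

The map $P_n\to J_n$ given by $\psi\mapsto\psi(\cdot,0)$ is surjective and equivariant. By Proposition 4.2, the locus is all of $J_n$, which has dimension $2n+2$. This holds for every $n$. ∎

### Theorem B(2)

*Step 1: products.* We claim that an irreducible periodic closed subset of $\prod P_n(X_i)$ that dominates $\prod X_i$ is the whole product.

Suppose it dominates $Y\times X_i$, where
$$Y=\prod_{l<i}P_n(X_l)\times\prod_{l>i}X_l.$$
Proposition 4.2, applied over $\overline{k(Y)}$, shows that it dominates $Y\times P_n(X_i)$. The claim follows by induction on $i$.

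*Step 2: reduction to a pair.* Pass to a minimal differentially dependent subfamily $x_1,\dots,x_r$. By part (1), $r\ge2$. Let $M$ be the algebraic closure of the differential field $k\langle x_1,\dots,x_{r-1}\rangle$. Part (1), applied over $M$, shows that $x_r$ is an $M$-point.

Let $V_i\subset\Omega_{M/k}$ be the span of the differentials of the two coordinates of $x_i$. Each $V_i$ is two-dimensional and preserved by $\sigma$.

The $n$-jets of $x_1,\dots,x_{r-1}$ form a generic point of $\prod_{i<r}J_n(X_i)$. Also, $P_n$ surjects onto $J_n\times_U\mathbb P(\Theta^*)$. A closed subset of $\prod_{i<r}\mathbb P(V_i)$ is defined over the algebraic closure of the field generated by these $n$-jets, for some $n$. So Step 1 shows that this product has no nonempty proper periodic closed subset. In particular, for $i<r$ the difference modules $V_i$ have no invariant lines and are pairwise non-isomorphic.

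Write $\Omega_{M/k}=\bigoplus_{i<r}\Omega_i$, where $\Omega_i$ has as a basis the components of the $d\partial^jx_i$ for $j\ge0$. Filter $\Omega_i$ by the order $j$. Since
$$\sigma(d\partial^jx_i)=\phi_i'(x_i)\,d\partial^jx_i+\text{terms of lower order},$$
each graded piece is isomorphic to $V_i$ as a difference module.

Suppose the projection $V_r\to\Omega_i$ is nonzero. Its top-order part is a nonzero equivariant map $V_r\to V_i$. This is an isomorphism, because $V_i$ has no invariant line. Hence the projection is nonzero for exactly one $i$. So $x_r$ is algebraic over $k\langle x_i\rangle$, and minimality gives $r=2$.

*Step 3: no derivatives occur.* Let $n$ be the order of $V_2$ in $\Omega_1$. Then $d\partial^jx_2$ has order $n+j$, with the same invertible leading matrix as $dx_2$. So every nonzero linear combination of the components of the $d\partial^jx_2$ has order at least $n$.

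By part (1), $x_1$ is algebraic over $k\langle x_2\rangle$. Hence the components of $dx_1$ are such combinations, and $n=0$. Thus $k(x_1,x_2)$ is finite over both $k(x_1)$ and $k(x_2)$.

*Step 4: the isogeny.* The field $k(x_1,x_2)$ is preserved by $\sigma$. By Lemma 3.4(1), it lies in both $k(\tilde X_1)$ and $k(\tilde X_2)$. Applying that lemma again shows that these two fields contain each other.

By Lemma 3.4(2), the resulting birational map $\tilde X_1\dashrightarrow\tilde X_2$ is an isomorphism. These surfaces have no nonzero vector fields, by Proposition 3.3. Their isomorphism scheme is therefore discrete, so the isomorphism is defined over $\overline{\mathbb K}$. Hence $x_1$ and $x_2$ are isogenous. ∎

### Corollary C

By Theorem B(1) and induction, it suffices to show that a non-special solution $x$ which is not algebraic over $L_{i-1}$ is not algebraic over $L_i$. For a step of differential transcendence degree at most $1$, this follows directly from Theorem B(1).

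For a linear step, put $k=\overline{L_{i-1}}$. If $Y$ solves a linear difference system, then $(Y,\partial Y,\dots,\partial^nY)$ solves a larger one. So suppose that $x$ is algebraic over $k(Y)$, where $\sigma Y=AY$ and $A\in\mathrm{GL}_m(k)$.

In the fraction field of the $(m+1)$-st tensor power of $k(Y,x)$ over $k$, take independent copies $(Y_j,x_j)$. Let $j$ be the least index with a linear relation
$$Y_j=\sum_{l<j}c_lY_l.$$
Applying $\sigma$ shows that every $c_l$ is fixed by $\sigma$.

The solution $x_j$ has transcendence degree $2$ over $k(Y_1,\dots,Y_{j-1})$. It has transcendence degree $0$ once all the $c_l$ are adjoined. Adjoining them one at a time, we reach a field preserved by $\sigma^{\pm1}$ over which it has transcendence degree $1$. This contradicts $(*)$. ∎
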